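\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\B}{\mathcal B}

\title{Closest Points for Segments and Hopcroft's Problem\\ with $O(n^{4/3-\eps})$ Comparisons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $n$ points and $n$ segments in the plane, the nearest point to every segment can be found in $O(n^{4/3})$ time [Wang, 2024]. The same bound holds for Hopcroft's problem, a special case [Chan and Zheng, 2022], and it has been conjectured to be optimal. We show that the exponent $4/3$ is not optimal for algebraic decision trees. For an absolute constant $\eps>0$, both problems have bounded-degree trees of depth $O(n^{4/3-\eps})$. As a consequence, both can be solved deterministically in $O(n^{4/3}/\log^{\eps}n)$ time on the real RAM. The coordinates are arbitrary real numbers, with no assumption on precision or spread.
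\end{abstract}

\section{Introduction}

In the \emph{segment-closest-point} problem, the input is $n$ points and $n$ segments in the plane, and the output is the point nearest to each segment. Bespamyatnikh~\cite{Bes} solved it in $n^{4/3}2^{O(\log^*n)}$ time, and Wang~\cite{Wang} in $O(n^{4/3})$ time. It contains \emph{Hopcroft's problem}, which asks whether one of $n$ points lies on one of $n$ lines. For that problem the same two bounds are due to Matou\v{s}ek~\cite{Mat} and to Chan and Zheng~\cite{CZ}. Erickson~\cite{Eri96} proved an $\Omega(n^{4/3})$ lower bound for a restricted class of partitioning algorithms. This has been conjectured to be the true complexity~\cite{CZ,Eri95}, and it is the benchmark for recent work on related problems~\cite{WangFaces,WangDist}. In general models, however, the known lower bound is only $\Omega(n\log n)$.

We prove that the lower bound cannot be extended to general models. There is an absolute constant $\eps>0$ for which the segment-closest-point problem, Hopcroft's problem, and offline halfplane range counting have
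\begin{itemize}
\item algebraic decision trees of depth $O(n^{4/3-\eps})$, in which every test has bounded degree and involves $O(1)$ input objects, and
\item deterministic real-RAM algorithms with running time $O(n^{4/3}/\log^{\eps}n)$.
\end{itemize}
To our knowledge, the best published bound in either model was $O(n^{4/3})$. The polynomial saving is for the number of comparisons, and we do not obtain it for the running time. The proof uses compactness and gives no explicit value of $\eps$. The coefficients of our tests are rational numbers that depend on $n$.

The idea is to infer most point--line comparisons instead of performing them. If the coordinates are generic, rounding them determines almost every sign. The difficult inputs have nearly $n^{4/3}$ pairs that are extremely close to incidences, possibly at many different scales. We show that such an input has a large part with two properties. First, in suitable coordinates this part does not collapse into tiny clusters. Second, it is almost rigid: apart from projective maps, it has at most one degree of freedom. Hence $O(n)$ of its point--line distances, together with one more parameter, determine the signs of the others. This yields short certificates, and a halving argument turns them into a decision tree.

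\paragraph{Other related work.}
Decision trees that beat the best known running time go back to Fredman~\cite{Fre}. They were found for 3SUM by Gr{\o}nlund and Pettie~\cite{GP} and by Kane, Lovett, and Moran~\cite{KLM}, well before the recent truly subquadratic algorithm~\cite{AV}. From~\cite{KLM} we take the idea of comparing residuals with one another and inferring large ones from small ones. Their theorem concerns linear tests, whereas ours are bilinear. Our halving argument is a variant of the $\Gamma$-algorithm framework of Chan and Zheng~\cite{CZ}, which Chan, Cheng, and Zheng~\cite{CCZ} used to remove nondeterminism.

The closest structural result is by Currier, Solymosi, and Yu~\cite{CSY}, building on~\cite{DGOS}. They showed that $cn^{4/3}$ exact incidences force a large subconfiguration with $O_c(1)$ degrees of freedom. We need a statement for $n^{4/3-\eps}$ approximate incidences, with only one nonprojective degree of freedom. We obtain it by lifting to lines in a higher dimension and applying polynomial partitioning~\cite{GK}, in the spirit of~\cite{ESZ,GZ}. Our argument against clustering is related to the stability of Young's inequality in torsion-free groups~\cite{CC}. For ultraproducts in incidence geometry, see~\cite{BB}.

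\paragraph{Outline.}
Section~\ref{sec:pre} defines certificates and gives two simple kinds. Section~\ref{sec:seg} treats the segment-closest-point problem and contains the main argument. Section~\ref{sec:hop} derives the results for lines.

\section{Preliminaries}\label{sec:pre}

We write a nonvertical line $\ell$ as $y=a_\ell x-b_\ell$. For a point--line pair $e=(p,\ell)$, the \emph{residual} is
\[
f_e=f(p,\ell)=y_p+b_\ell-a_\ell x_p .
\]
Duality exchanges $(x,y)$ with $(a,b)$ and preserves $f$. Let $p^\ell$ be the point of $\ell$ with abscissa $x_p$. A \emph{graph} is a set of point--line pairs, called its \emph{edges}. We drop subscripts when the edge is understood.

A \emph{test} asks for the sign of a bounded-degree polynomial with rational coefficients in the coordinates of $O(1)$ input objects. Our real RAM has $+,-,\times,\div$ and comparisons on reals, and $O(\log n)$-bit integer words. It has no floor function.

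\paragraph{Certificates.}
Consider an instance with at most $s$ points and $s$ nonvertical lines, and fix a large absolute constant $C_0$. An \emph{expression} applies at most $C_0$ arithmetic operations to input coordinates and to integers of absolute value at most $s^{C_0}$. There are $s^{O(1)}$ expressions.

We also need some special thresholds. Consider all systems of at most $4s$ polynomial equations in at most $4s$ unknowns, of degree at most $C_0$, with integer coefficients of absolute value at most $s^{C_0}$. There are $2^{s^{O(1)}}$ such systems. A point in every connected component of a real solution set can be computed in singly exponential time~\cite{BPR}. So in $2^{s^{O(1)}}$ time we can compute
\begin{itemize}
\item a set $\Theta$ containing every coordinate of every isolated real solution of these systems, and
\item a set $T$ of rationals with a member strictly between any two members of $\Theta$.
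\end{itemize}

A \emph{query} compares an expression with $0$ or with a member of $T$, or reports a division by zero. It amounts to $O(1)$ tests. A set of queries \emph{settles} a graph $H$ if every real input giving the same answers as ours has the same sign of $f_e$ for all $e\in H$. Let $\cost(H)$ be the least size of such a set. Cost is subadditive and invariant under duality.

\paragraph{Cuttings.}
The usual divide-and-conquer gives the following bounds.

\begin{lemma}\label{lem:cut}
\emph{(a)} A graph on $M$ points and $N$ lines has cost at most $s^{o(1)}((MN)^{2/3}+M+N)$.
\emph{(b)} For $1\le\sigma\le s^{1/3}$, some $s^{4/3+o(1)}/\sigma$ queries settle all but $s^{4/3+o(1)}\sigma^2$ pairs.
\end{lemma}

\begin{proof}
We claim that for $1\le r\le M$, some $s^{o(1)}(Mr+N)$ queries settle all pairs outside $s^{o(1)}r^2$ products, each of at most $M/r$ points and $\lceil N/r^2\rceil$ lines. Put $r_0=\lceil\log s\rceil$ and dualize. By the $\eps$-net theorem~\cite{HW}, some $O(r_0\log r_0)$ dual lines have a vertical decomposition in which each relatively open cell is crossed (met but not contained) by at most $M/r_0$ dual lines. A cell is defined by $O(1)$ objects, so $r_0^{O(1)}(M+N)$ queries compare all objects with all cells. Split the dual points in each cell into groups of at most $\lceil N/r_0^2\rceil$, and recurse on each group with the lines crossing its cell. Each of the $O(\log s/\log r_0)$ levels loses a factor $O(\log^2r_0)$, which proves the claim.

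Taking $r=M$ bounds the cost by $s^{o(1)}(M^2+N)$, and dually by $s^{o(1)}(N^2+M)$. This gives (a) unless $\sqrt M<N<M^2$. In that case take $r=(N^2/M)^{1/3}$ and apply the dual bound to each product. For (b), apply the claim and then its dual, both with $r=s^{1/3}/\sigma$.
\end{proof}

\begin{lemma}\label{lem:sep}
For any nonvertical line $m$, the pairs $(p,\ell)$ such that $p\ne p^\ell$ and the closed segment $\overline{pp^\ell}$ meets $m$ form a graph of cost $O(s)$.
\end{lemma}

\begin{proof}
The lines that meet all these vertical segments form a closed convex set in the dual plane. We may therefore replace $m$ by a line through two segment endpoints, or by a horizontal line through one if all abscissas agree. Now $m$ is given by expressions. With $O(s)$ queries, record the side of $m$ containing each point, the comparison of each line with $m$ in slope and intercept, and the sorted order of the abscissas of the points and of the crossings $\ell\cap m$. This determines the positions of $p$ and $p^\ell$ (above, on, or below $m$) for every pair. For our pairs the two positions differ, so they determine the sign of $f$.
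\end{proof}

\section{The segment-closest-point problem}\label{sec:seg}

\subsection{A review of the known recursion}

Let $t(n)$ be the time needed for $n$ points and $n$ segments. Bespamyatnikh~\cite{Bes} gave a primal and a dual reduction; see recurrences (1) and (2) in~\cite{Wang}. Applying them in succession gives, for $1\le r\le n^{1/3}$,
\begin{equation}\label{eq:rec}
t(n)=O(nr\log^2n)+O(r^4)\cdot t(n/r^3).
\end{equation}
Each subproblem consists of some of the input points and segments. For constant $r$, the reduction builds cuttings of constant size, Voronoi diagrams, and convex hulls, and it accesses the input only through tests.

\subsection{Our new algorithm}\label{sec:alg}

The following lemma is the core of the paper. We prove it in Sections~\ref{sec:limit}--\ref{sec:cert}.

\begin{lemma}\label{lem:main}
There is $\eps_0>0$ such that the following holds for all sufficiently large $s$. Every graph with at least $s^{4/3-\eps_0}$ edges, on at most $s$ distinct points and $s$ distinct lines, has a nonempty subgraph $H$ with $\cost(H)\le s^{-\eps_0}|H|$.
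\end{lemma}

\begin{corollary}\label{cor:cert}
The graph of all pairs has cost $O(s^{4/3-\eps_1})$, where $\eps_1=\eps_0/5$.
\end{corollary}

\begin{proof}
Remove duplicates with $O(s)$ queries, and apply Lemma~\ref{lem:cut}(b) with $\sigma=s^{\eps_0/4}$. This leaves $s^{4/3+\eps_0/2+o(1)}$ pairs. Remove subgraphs given by Lemma~\ref{lem:main} for as long as possible, at total cost $s^{4/3-\eps_0/2+o(1)}$. Query the fewer than $s^{4/3-\eps_0}$ remaining pairs individually.
\end{proof}

\begin{lemma}\label{lem:explore}
For $s$ points and $s$ segments, there is an \emph{exploration} procedure making $s^{O(1)}$ tests. Its outcomes determine an output and a \emph{certificate}: a list of $O(s^{4/3-\eps_1})$ tests, with their outcomes on the input, such that the output is correct for every input having these outcomes.
\end{lemma}

\begin{proof}
Find the nearest neighbor of every endpoint with a Voronoi diagram, and put these $O(s\log s)$ tests on the list. A segment has only one other candidate. It is the point $q$ nearest to the supporting line among those in the slab between the perpendiculars through the two endpoints. Find $q$ by brute force. Its correctness follows from the positions of all points relative to four lines: the two perpendiculars, the parallel to the segment through $q$, and the reflection of this parallel in the supporting line. If the slab is empty, the first two suffice.

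This gives an instance with $s$ points and at most $4s$ lines, each given by bounded-degree rational functions of $O(1)$ input objects. A shear by an integer of size $O(s)$ makes all lines nonvertical. Learn the answers to all queries of this instance, by comparing every expression with $0$ and locating it in $T$ by binary search. These answers determine a smallest set of queries that settles all pairs. Add it to the list, with $O(1)$ tests per segment to compare the candidates. Corollary~\ref{cor:cert} bounds the length.
\end{proof}

\paragraph{The decision tree.}
Let $s=\lceil n^\delta\rceil$ for a small constant $\delta$. Iterate~\eqref{eq:rec} with a large constant $r$. For any fixed $\delta'>0$, this produces $O((n/s)^{4/3+\delta'})$ subproblems of size at most $s$, using $O(s\log^2n)$ tests per subproblem.

Consider all tests that an exploration or its certificate could contain, over all subsets of the input. There are $2^{s^{O(1)}}$ of them, of bounded degree in $O(n)$ variables. Hence they have at most $2^{ns^{O(1)}}$ realizable sign patterns~\cite{BPR}. We maintain a set of \emph{active} patterns, initially all of them, that always contains the pattern of the input.

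For each subproblem in turn, every active pattern determines a run of the exploration. If one run is shared by more than half of the active patterns, perform the tests of its certificate. If they all have the listed outcomes, the subproblem is solved. In every other case, carry out the exploration and keep only the patterns that give the observed run. This run is not shared by a majority, so the number of active patterns is at least halved.

There are therefore at most $ns^{O(1)}$ explorations in all, and the number of tests is
\begin{equation}\label{eq:depth}
O\big((n/s)^{4/3+\delta'}(s^{4/3-\eps_1}+s\log^2n)\big)+ns^{O(1)} .
\end{equation}
Choose $\delta$ so that the last term is $O(n^{5/4})$, and then choose $\delta'$ much smaller than $\delta\eps_1$. The depth is $O(n^{4/3-\eps_2})$ for a constant $\eps_2>0$.

\subsection{Passing to a limit}\label{sec:limit}

Suppose Lemma~\ref{lem:main} is false. Take counterexamples with $\eps_0\to0$ and $s\to\infty$, and form their ultraproduct. We obtain an infinite integer $s$, a hyperfinite instance over the hyperreals, and a graph $G$ with at least $s^{4/3-o(1)}$ edges such that
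\begin{equation}\label{eq:irr}
|H|\le s^{o(1)}\cost(H)\quad\text{for every internal }H\subseteq G .
\end{equation}
Here and below $o(1)$ is an infinitesimal. We write $u\prec v$ if $u/v$ is infinitesimal, $u\preceq v$ if it is finite, and $\st$ for the standard part. A \emph{constant} is a standard real, which may depend on $G$. Exponents in $s^{O(1)}$ are absolute, so $C_0$ does not depend on $G$.

By~\eqref{eq:irr} and Lemma~\ref{lem:cut}(a), there is an infinitesimal $\eta$, with $s^\eta\ge2$, such that $|G|\ge s^{4/3-\eta}$ and every subgraph on $M$ points and $N$ lines has at most $s^\eta((MN)^{2/3}+M+N)$ edges. Put $\gamma=\sqrt\eta$ and $\theta=2/3-\gamma$. Choose nonempty internal sets $P$ of points and $L$ of lines maximizing
\begin{equation}\label{eq:pot}
\frac{|G\cap(P\times L)|-s^\eta(|P|+|L|)}{(|P||L|)^\theta}.
\end{equation}
The maximum is at least $s^{2\gamma-2\eta}$, as the whole graph shows, and at most $s^\eta(|P||L|)^\gamma$. Hence $|P||L|\ge s^{2-3\gamma}$. Replace $G$ by $G\cap(P\times L)$, which still has $s^{4/3-o(1)}$ edges. Let $\Delta_P=|G|/|P|$ and $\Delta_L=|G|/|L|$.

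Let $\mu^*,\nu^*,\lambda^*$ be the normalized counting measures on $P,L,G$. Maximality gives, for all internal $X\subseteq P$ and $Y\subseteq L$,
\begin{equation}\label{eq:hypint}
\lambda^*(X\times Y)\le(\mu^*(X)\nu^*(Y))^\theta+s^{-1/4}(\mu^*(X)+\nu^*(Y)).
\end{equation}
So the associated Loeb measures~\cite{Loeb} satisfy, for all measurable $X$ and $Y$,
\begin{equation}\label{eq:hyp}
\lambda(X\times Y)\le(\mu(X)\nu(Y))^{2/3}.
\end{equation}
Call a set \emph{large} if it is internal and has positive measure. Every set of positive measure contains a large set. We also use \emph{exhaustion}: if every large subset of $S$ contains a large set with some property, then finitely many disjoint such sets cover all but an arbitrarily small part of $S$.

By Lemma~\ref{lem:sep} and~\eqref{eq:irr}, the edges behave like exact incidences in the following sense.
\begin{quote}
\textbf{Separation.} For every fixed line $m$, almost every edge has $p$ and $p^\ell$ on the same side of $m$, or both on $m$.
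\end{quote}
Everything so far is self-dual. Our goal is a large set of edges of cost $O(s)$, which contradicts~\eqref{eq:irr}.

\begin{lemma}\label{lem:split}
If $S$ is a union of finitely many sets of edges $S_i\subseteq X_i\times Y_i$, each of measure at most $\delta$, then
\[
\lambda(S)\le\delta^{1/4}\Big(\sum_i\mu(X_i)\Big)^{1/2}\Big(\sum_i\nu(Y_i)\Big)^{1/2}.
\]
In particular, $\lambda(S)\le\delta^{1/4}\sqrt{jj'}$ if each point lies in at most $j$ sets $X_i$ and each line in at most $j'$ sets $Y_i$.
\end{lemma}

\begin{proof}
By~\eqref{eq:hyp}, $\lambda(S_i)\le\delta^{1/4}\lambda(S_i)^{3/4}\le\delta^{1/4}(\mu(X_i)\nu(Y_i))^{1/2}$. Apply Cauchy--Schwarz.
\end{proof}

We often sort a large set of edges by a key that depends only on the point, or only on the line, and cut it into a constant number $k$ of \emph{blocks} of equal measure. The edges of one vertex have measure zero, so we can keep them together. The least and greatest keys of a block are its \emph{boundary values}.

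\begin{lemma}\label{lem:pinch}
Let $S$ be a large set of edges and $h$ a linear form on the plane. There are edges $(p,\ell),(p',\ell)\in S$ with a common line, and a large subset of $S$, all of whose points $q$ satisfy $h(p^\ell)\le h(q)\le h(p'^{\,\ell})$.
\end{lemma}

\begin{proof}
Cut $S$ into $k$ blocks by $h$. By separation, we may assume that $h(p)$ and $h(p^\ell)$ compare in the same way with all boundary values. For large $k$, Lemma~\ref{lem:split} shows that some line occurs in three blocks. Take the middle one.
\end{proof}

In particular, \emph{no single slope has positive measure}. If a large set of edges had slope $a_0$, Lemma~\ref{lem:pinch} would make $y-a_0x$ take a single value on a large subset. By separation, almost all edges of that subset would have the same line, which is impossible. Dually, no single abscissa has positive measure.

\subsection{Finding good coordinates}\label{sec:frame}

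We want coordinates in which slopes and abscissas are bounded and do not collapse into infinitesimal clusters. We first show that the slopes do not all have different orders of magnitude.

\begin{lemma}\label{lem:scale}
For every large set $S$ of edges and every $a_0$, there is $r>0$ such that $r\le|a-a_0|\le2r$ on a large subset of $S$.
\end{lemma}

\begin{proof}
Shear so that $a_0=0$, and discard the edges with $a=0$. Cut $S$ into $k$ blocks by $x$, keeping equal abscissas together, and also into $k$ blocks by $y$. The boundary values define a grid. By separation, we may assume that no grid line separates $p$ from $p^\ell$. Call an edge \emph{good} if, for some grid vertex $c$, the slope of $\overline{cp^\ell}$ lies between $a/2$ and $2a$.

Take three edges of one line $\ell$, with abscissas $x_1<x_2<x_3$, such that the middle one shares no block with the other two. Say $x_3-x_2\ge x_2-x_1$; the other case is symmetric. A vertical grid line meets $\ell$ at an abscissa $z\in[x_1,x_2]$, and a horizontal one meets it at an abscissa $z'\in[x_1,x_2]$. The slope from their common vertex to the point of $\ell$ with abscissa $x_3$ is $a(x_3-z')/(x_3-z)$. So the third edge is good.

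Now take the leftmost bad edge of $\ell$, and then the leftmost bad edge sharing no block with it. By the above, every bad edge of $\ell$ shares a block with one of these two. Lemma~\ref{lem:split}, applied to each kind of block, bounds the measure of the bad edges by $O(k^{-1/4})$. Hence, for large $k$, a large set $S'$ of edges is good with the same vertex $c$.

Cut $S'$ into $k'$ blocks by $|a|$, with ranges $[\alpha_i,\beta_i]$. If $\beta_i\le2\alpha_i$ for some $i$, we are done. Otherwise, no number lies in more than three of the intervals $[\alpha_i/2,2\beta_i]$. By separation, almost every edge of block $i$ has the absolute slope of $\overline{cp}$ in the $i$th interval. So each point occurs in at most three blocks, which contradicts Lemma~\ref{lem:split} for large $k'$.
\end{proof}

\begin{lemma}\label{lem:arch}
Every large set $S$ of edges has a large subset on which, for suitable $a_0$ and $A>0$, the value $\st((a-a_0)/A)$ is finite and has an atomless distribution.
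\end{lemma}

\begin{proof}
Suppose not. Call a set \emph{narrow} at a given value or point if its diameter is infinitesimal compared with its distance from that value or point. For any $a_0$, the standard part of $(a-a_0)/r$ in Lemma~\ref{lem:scale} must have an atom. So every large subset of $S$ has a large subset whose slopes are narrow at $a_0$.

\medskip\noindent\emph{Step 1: three directions.}
Cut $S$ into $k$ blocks by slope, with $k$ large. By exhaustion, half of $S$ is covered by finitely many disjoint large sets whose slopes are narrow at all boundary values. Each of these sets lies in one block. From each, discard the edges of points having fewer than $\delta\Delta_P$ edges in it. The loss is small if the constant $\delta>0$ is small. By Lemma~\ref{lem:split}, the points that occur in at most two blocks carry measure $O(k^{-1/4})$.

Hence there are three of the sets, $S_1,S_2,S_3$, in different blocks, and a large set $P'$ of points having at least $\delta\Delta_P$ edges in each. Let $I_i$ be the interval spanned by the slopes of $S_i$. Its length is infinitesimal compared with its distance from the other two. A line with slope in $I_i$ is an \emph{$i$-line}.

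Pick $\alpha_i\in I_i$. With indices modulo $3$, define
\[
h_i(x,y)=(\alpha_{i+1}-\alpha_{i+2})(y-\alpha_ix),\qquad\|v\|=\max_i|h_i(v)| .
\]
Then $h_1+h_2+h_3=0$, and every nonzero vector $v$ along an $i$-line satisfies
\begin{equation}\label{eq:dir}
h_i(v)\prec\|v\| .
\end{equation}
Indeed, for $v=(1,a)$ with $a\in I_1$, both $a-\alpha_1\prec\alpha_1-\alpha_2$ and $a-\alpha_1\prec\alpha_1-\alpha_3$ hold. Thus $h_1(v)\prec(\alpha_1-\alpha_2)(\alpha_1-\alpha_3)\preceq h_2(v)$.

A \emph{ball} is a set $\{u:\|u-c\|\preceq r\}$ with $r>0$. It is a countable union of hexagons, and any two balls are nested or disjoint. By~\eqref{eq:dir}, if an $i$-line and a $j$-line with $i\ne j$ both meet a ball, then they cross inside it. For a ball $\B$, let $m(\B)=\mu(P'\cap\B)$, and let $\nu_i(\B)$ be the measure of the $i$-lines meeting $\B$.

\medskip\noindent\emph{Step 2: small balls.}
We claim that for any point $c$, every large $X\subseteq P'$ has a large subset narrow at $c$. Take $c$ as the origin. Since $h_1+h_2+h_3=0$, we may pass to a subset and renumber so that $|h_1|,|h_2|\ge\|\cdot\|/2>0$ on $X$. By separation, the same holds at $p^\ell$ for almost every edge at $X$. For two such points $u,u'$ on a $1$-line, \eqref{eq:dir} gives $h_1(u)/h_1(u')=1+o(1)$. Apply Lemma~\ref{lem:pinch} to these edges of $S_1$. It gives a large subset of $X$ on which $h_1$ varies only by a factor $1+o(1)$. Repeating with $S_2$ and $h_2$ proves the claim.

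Now fix a constant $\zeta>0$ and cut $P'$ into blocks of measure less than $\zeta$ by $h_1$, and also by $h_2$. A ball is a product of two convex sets in the coordinates $(h_1,h_2)$. So every ball with $m>\zeta$ contains a vertex of the resulting grid. Apply the claim to all grid vertices and use exhaustion. It follows that all but an arbitrarily small part of $P'$ is covered by finitely many disjoint balls with $m\le\zeta$.

\medskip\noindent\emph{Step 3: a ball of nearly maximal density.}
The edges of $S_i$ at $P'\cap\B$ have measure at least $\delta m(\B)$. By separation, almost all of their lines meet $\B$. So~\eqref{eq:hyp} gives $\nu_i(\B)\ge\delta^{3/2}m(\B)^{1/2}$, and therefore
\[
\Psi(\B):=(\nu_1(\B)\nu_2(\B)\nu_3(\B))^{2/3}\ge\delta^3m(\B).
\]
Thus $\kappa=\sup m/\Psi$, taken over balls with $m>0$, is finite. Fix a small constant $\vartheta>0$ and a ball $\B$ with $m(\B)\ge(1-\vartheta)\kappa\Psi(\B)>0$. By Step 2, it contains finitely many disjoint balls $\B_k$ whose weights $m_k=m(\B_k)/m(\B)$ satisfy $m_k\le\vartheta$ and $\sum_km_k\ge1-\vartheta$.

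Choose an $i$-line and a $j$-line independently among those meeting $\B$. Their crossing lies in $\B_k$ exactly when both meet $\B_k$. This has probability
\[
\pi_{ij}(k)=\frac{\nu_i(\B_k)\nu_j(\B_k)}{\nu_i(\B)\nu_j(\B)} .
\]
By the choice of $\B$,
\[
(1-\vartheta)m_k\le\Psi(\B_k)/\Psi(\B)=(\pi_{12}(k)\pi_{13}(k)\pi_{23}(k))^{1/3}.
\]
The geometric means on the right sum to at least $1-2\vartheta$, while the corresponding arithmetic means sum to at most $1$. We have $(u+v+w)/3-(uvw)^{1/3}\ge(\sqrt u-\sqrt v)^2/3$, by the inequality of means for $\sqrt{uv},\sqrt{uv},w$. With Cauchy--Schwarz, this gives
\begin{equation}\label{eq:close}
\sum_k|\pi_{ij}(k)-m_k|=O(\sqrt\vartheta)\qquad\text{for all }i\ne j ,
\end{equation}
with an absolute implied constant.

\medskip\noindent\emph{Step 4: counting signs.}
For points $u\ne u'$, let $\sigma_i$ be the sign of $\st(h_i(u-u')/\|u-u'\|)$. Put $\sigma_i=0$ if $u=u'$. For $u\ne u'$, the three standard parts sum to zero and are not all zero, so
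\begin{equation}\label{eq:signs}
\sigma_1\sigma_2+\sigma_1\sigma_3+\sigma_2\sigma_3=-1 .
\end{equation}
If $u\in\B_k$ and $u'\in\B_{k'}$ with $k\ne k'$, the signs depend only on $k$ and $k'$.

Let $u=\ell_i\cap\ell_j$ and $u'=\ell_i'\cap\ell_j'$ be two independent crossings chosen as in Step 3. Exchanging $\ell_j$ and $\ell_j'$ preserves the distribution. Any ball containing $u$ and $u'$ meets all four lines, so it contains the two new crossings, and conversely. Hence the exchange preserves the order of magnitude of $\|u-u'\|$. By~\eqref{eq:dir}, it preserves $\sigma_i$ and negates $\sigma_j$. So $\sigma_i\sigma_j$ has expectation zero.

By~\eqref{eq:close}, this gives $\sum_{k\ne k'}m_km_{k'}\sigma_i\sigma_j=O(\sqrt\vartheta)$ for each of the three pairs $i,j$. By~\eqref{eq:signs}, these three sums add up to $-1+O(\vartheta)$. This is a contradiction for small $\vartheta$.
\end{proof}

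\paragraph{Normalization.}
Apply Lemma~\ref{lem:arch} and then its dual, obtaining a large set $S$. An affine map preserving the vertical direction takes the extreme abscissas and the extreme slopes of $S$ to $0$ and $1$. Now $\st x$ and $\st a$ are atomless on $S$. Apply Lemma~\ref{lem:pinch} with $h=y$, and translate vertically so that its line passes through the origin. On a large subset we then have $y\in[0,1]$, and by separation $|b|\le1$. The new coordinates are expressions, and all residuals are multiplied by one positive expression.

Fix a large absolute constant $C_1$. With $O(s)$ queries, we can round all new coordinates finely enough to settle every edge with $|f_e|>s^{-C_1}$. By~\eqref{eq:irr}, these edges have measure zero. We have reached a large set $S$ with the following self-dual properties:
\begin{equation}\label{eq:good}
|x|,|y|,|a|,|b|\le1,\qquad|f_e|\le s^{-C_1},\qquad\st x\text{ and }\st a\text{ are atomless.}
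\end{equation}
Partition the real values of $\st a$ into short intervals and apply Lemma~\ref{lem:split}. This gives the following fact and its dual.
\begin{quote}
\textbf{Independence.} If each point specifies boundedly many real numbers, then the edges of $S$ for which $\st a$ is among the numbers specified by $p$ have measure zero.
\end{quote}

\subsection{Finding an almost rigid subgraph}\label{sec:rigid}

We select a subgraph $H$ with small residuals whose points also have many edges with larger residuals. We then show that $H$ is almost rigid.

\paragraph{Choosing a threshold.}
Let $\delta=\lambda(S)/5$. Label each point by the $\lceil\delta\Delta_P\rceil$th smallest value of $|f_e|$ among its edges in $S$, or by $\infty$ if it has too few edges. Label the lines likewise, using $\Delta_L$. The edges whose $|f_e|$ is below the label of one of their ends have measure at most $2\delta$.

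Cut the other edges into $k$ blocks by the label of the point. If no boundary value lies weakly between the two labels of an edge, then both labels are strictly inside the range of one block. By Lemma~\ref{lem:split}, such edges have measure at most $k^{-1/4}$. So a single value $\tau$ lies weakly between the two labels on a large set $S^+$. By duality, we may assume that on $S^+$ the label of the point is at most $\tau$. Then $|f_e|\ge\tau$ on $S^+$.

For a small constant $\delta'>0$, the set $P^+$ of points with at least $\delta'\Delta_P$ edges in $S^+$ is large. Each of these points has at least $\delta\Delta_P$ edges in $S$ with $|f_e|\le\tau$. Those edges form a large set $S^-$.

\paragraph{Choosing the subgraph.}
Let $c=\lambda(S^-)$ and $c'=(c/3)^{12}$. Divide the slopes into intervals of constant length $t$. Whenever a point has at least $c'\Delta_P/8$ edges of $S^-$ in one interval, delete these edges. Do the dual deletion as well. By~\eqref{eq:good} and Lemma~\ref{lem:split}, the measure deleted tends to $0$ with $t$. Fix $t$ so that half of $S^-$ survives.

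Among the surviving edges, choose the induced subgraph $H$ that maximizes~\eqref{eq:pot} with the exponent $3/5$ in place of $\theta$. Let $P_H$ and $L_H$ be its vertex sets. In normalized measure the maximum is at least $c/3$. Hence~\eqref{eq:hypint} gives $\mu(P_H)\nu(L_H)\ge(c/3)^{16}$, and so $\lambda(H)\ge(c/3)^{11}$. Maximality has two further consequences.
\begin{enumerate}
\item[(H1)] Every point of $H$ has degree at least $c'\Delta_P$, as we see by trying to delete it. Therefore any half of its edges includes two whose slopes differ by at least $t$. The dual statement holds for lines.
\item[(H2)] Suppose $X\subseteq P_H$ and $Y\subseteq L_H$ have positive measure, and almost every edge of $H$ has both ends or neither end in $X\cup Y$. Then $X$ and $Y$ have full measure in $P_H$ and $L_H$. Indeed, their relative measures $u,v$ satisfy $1\le(uv)^{3/5}+((1-u)(1-v))^{3/5}$. With exponent $1/2$ the right side would be at most $1$, so $uv=1$.
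\end{enumerate}

\paragraph{Fixing four points.}
For a standard line $m$, the edges of $H$ with $\st p\in m$ have measure zero. For such an edge, either $\st\ell=m$, or $\st x$ is determined by $\ell$; both cases are null by independence. So $H$ has four points whose standard parts are in general position. Apply the projective map that moves these four points to nearest points of the grid $s^{-C_1}\mathbb Z^2$. It is within $O(s^{-C_1})$ of the identity.

The new coordinates are again expressions. Each residual $f(p,\ell)$ is multiplied by two expressions, one for $p$ and one for $\ell$, both equal to $1+o(1)$. Standard parts do not change, and (H1) holds with $t/2$. We use these coordinates from now on.

\paragraph{Counting degrees of freedom.}
A \emph{motion} $\varphi$ assigns a vector $(x',y')$ to each point of $H$ and a vector $(a',b')$ to each line. The Jacobian $J$ of the residuals of $H$ acts by
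\[
(J\varphi)_e=y'+b'-ax'-a'x .
\]

\begin{lemma}\label{lem:flex}
There is no $10$-dimensional space of motions all satisfying $\|J\varphi\|_\infty\le s^{-1}\|\varphi\|_\infty$.
\end{lemma}

\begin{proof}
Suppose there is one. Choose a basis $\varphi_1,\dots,\varphi_{10}$ that is orthonormal in $L^2(\mu^*+\nu^*)$. A unit vector $\varphi$ of this space has $\|\varphi\|_\infty\le\sqrt s$, so $\|J\varphi\|_\infty\le s^{-1/2}$.

\medskip\noindent\emph{Step 1: a unit vector is not infinitesimal almost everywhere.}
Let $\beta(m)$ be the $(\mu^*+\nu^*)$-measure of the vertices with $|\varphi_v|>m$. Two neighbors separated as in (H1) determine $\varphi_v$ through a $2\times2$ linear system with bounded inverse. So there is a constant $A$ with the following property for $m\ge s^{-1/2}$: every vertex with $|\varphi_v|>Am$ has at least half of its edges going to vertices with $|\varphi|>m$. By~\eqref{eq:hypint},
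\[
\beta(Am)\le(4/c')\big(\beta(m)^{2\theta}+2s^{-1/4}\beta(m)\big).
\]
Since $2\theta>1.3$, there is a constant $\beta_0>0$ such that $\beta(m)\le\beta_0$ implies $\beta(Am)\le\beta(m)/(2A^2)$. Iterating, $\beta(m)\le\beta_0$ implies that $\varphi$ has norm $O(Am)$. Hence $\beta(m)>\beta_0$ for some constant $m>0$.

\medskip\noindent\emph{Step 2: a function field.}
For almost every edge of $H$, the \emph{point data} $(x,y,x_i',y_i')_{i\le10}$ and the \emph{line data} $(a,b,a_i',b_i')_{i\le10}$ are finite. For the rest of this proof, these letters denote their standard parts. They satisfy
\[
y=ax-b,\qquad z_i:=y_i'-ax_i'=a_i'x-b_i' .
\]
Among real algebraic sets that contain the data of a positive measure of edges of $H$, choose a minimal one, $V$. It is irreducible, and its proper algebraic subsets have measure zero. Let $F$ be its function field, in which $\R$ is algebraically closed. Let $F_P$ and $F_L$ be the subfields generated by the point data and by the line data. By independence, $a$ is transcendental over $F_P$, and $x$ is transcendental over $F_L$. We need two more facts.
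\begin{enumerate}
\item[(i)] The elements $x,y,a,z_i,z_j$ are algebraically dependent.
\item[(ii)] Three point coordinates that are algebraic over $F_L(x)$ are algebraically dependent.
\end{enumerate}
Suppose one of these fails, for a tuple $w$ of $d=5$ or $d=3$ elements. The distribution of $w$ on $V$ gives measure zero to every hypersurface of $\R^d$. By polynomial partitioning~\cite{GK}, applied with the Stone--Tukey theorem for measures~\cite{ST}, for every $D$ there is a nonzero polynomial of degree at most $D$ whose complementary cells each have measure $O(D^{-d})$. We classify edges by the cell containing $w$.

In case (i), fixing either the point or the line confines $w$ to a straight line, which meets at most $D+1$ cells. Lemma~\ref{lem:split} bounds the measure of $V$ by $O(D^{-5/4}\cdot D)$. In case (ii), the point determines $w$. Off a proper algebraic subset of $V$, the line confines $w$ to an algebraic curve of bounded degree, which meets $O(D)$ cells by B\'ezout's theorem. The bound is now $O(D^{-3/4}\cdot D^{1/2})$. Both bounds tend to $0$ as $D\to\infty$, a contradiction.

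\medskip\noindent\emph{Step 3: the $z_i$ span at most nine dimensions over $\R$.}
Let $\partial_P$ be differentiation in $a$ on $F_P(a)$, and let $\partial_L$ be differentiation in $x$ on $F_L(x)$. Both fields contain $x,y,a$ and all $z_i$, and $\partial_P^2z_i=\partial_L^2z_i=0$. The elements $x,y,a$ are algebraically independent. Indeed, applying $\partial_L$ to an irreducible relation $R(x,y)=0$ would give $R_x+aR_y=0$, and hence $R_x=R_y=0$, which is impossible. Write $\partial_x,\partial_y,\partial_a$ for the partial derivatives, and put $Z=\partial_x+a\partial_y$.

Suppose that $z$ is in the span of the $z_i$ and is algebraic over $\R(x,y,a)$. On $\R(x,y,a,z)$ we have $\partial_P=\partial_a$ and $\partial_L=Z$. From $\partial_a^2z=0$ we get $z=u-av$, with $u$ and $v$ algebraic over $\R(x,y)$. Comparing powers of $a$ in $Z^2z=0$ gives
\[
u_{xx}=0,\qquad v_{xx}=2u_{xy},\qquad u_{yy}=2v_{xy},\qquad v_{yy}=0 .
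\]
Differentiating once more shows that all third derivatives of $u$ and $v$ vanish. So $u$ and $v$ are quadratic polynomials subject to four independent conditions. Thus such elements $z$ span at most eight dimensions.

It remains to treat the case where some $z_i$, say $z_1$, is transcendental over $\R(x,y,a)$. Put $F_1=\R(x,y,a,z_1)$. We claim that $x_1'$ is transcendental over $F_1$. Otherwise $y_1'=z_1+ax_1'$ is algebraic over $F_1$ too, and $\R(x,y,x_1',y_1',a)$ has transcendence degree $4$. Then three of $x,y,x_1',y_1'$ are algebraically independent. They are algebraic over $F_1\subseteq F_L(x)$, contrary to (ii). Dually, $a_1'$ is transcendental over $F_1$.

By (i), each $z_j$ is algebraic over $F_1$. Let $\partial_z$ be the partial derivative in $z_1$. On $F_1(z_j)$ we have $\partial_P=\partial_a-x_1'\partial_z$ and $\partial_L=Z+a_1'\partial_z$. Therefore
\[
(\partial_a^2-2x_1'\partial_a\partial_z+x_1'^2\partial_z^2)z_j=0,\qquad(Z^2+2a_1'Z\partial_z+a_1'^2\partial_z^2)z_j=0 .
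\]
By transcendence, each coefficient of these two quadratics vanishes. So $c_j=\partial_zz_j$ is annihilated by $\partial_z$, $\partial_a$ and $Z$, and hence by the commutator $[\partial_a,Z]=\partial_y$. Thus $c_j\in\R$. Now $z_j-c_jz_1$ is annihilated by $\partial_z$, so it is algebraic over $\R(x,y,a)$ and lies in the space of dimension at most eight. This proves Step 3.

\medskip\noindent\emph{Step 4: the contradiction.}
Some real unit combination $\varphi$ of the $\varphi_i$ therefore has $z=y'-ax'=0$ on a positive measure of edges. Let $X$ and $Y$ be the sets of points and lines at which $\st\varphi=0$. If $z=0$ and $p\notin X$, then $a=y'/x'$ is determined by $p$. By independence and its dual, almost every edge with $z=0$ has both ends in $X\cup Y$. Conversely, an edge with one end in $X\cup Y$ has $z=0$. By (H2), $\varphi$ is infinitesimal almost everywhere. This contradicts Step 1.
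\end{proof}

\subsection{Building a short certificate}\label{sec:cert}

\paragraph{Local coordinates.}
Let $\xi$ be the vector of the $d\le4s$ coordinates of the vertices of $H$ other than the four fixed points. Restrict $J$ to these columns. \emph{At most one singular value of this matrix is below $s^{-3}$.}

Otherwise, a two-dimensional space of motions would vanish at the four points and satisfy $\|J\varphi\|_\infty\le s^{-2}\|\varphi\|_\infty$. The infinitesimal projective transformations give an eight-dimensional space of motions $\psi$. They change each residual at a rate proportional to itself, so $\|J\psi\|_\infty=O(s^{-C_1})\|\psi\|_\infty$. Also, $\|\psi\|_\infty$ is bounded by a constant times the size of $\psi$ at the four points. Hence $\|\varphi\|_\infty+\|\psi\|_\infty=O(\|\varphi+\psi\|_\infty)$, and the sum of the two spaces contradicts Lemma~\ref{lem:flex}.

Let $u$ be the coordinate in which the last right singular vector has its largest entry. Deleting that column leaves a matrix with least singular value at least $s^{-O(1)}$. Choose a set $B$ of $d-1$ rows maximizing the absolute determinant. By Cramer's rule, every other row is a combination of these with coefficients in $[-1,1]$. So the square matrix given by $B$ has an inverse of norm $s^{O(1)}$. These exponents do not depend on $C_1$.

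Let $Q$ be a cube of the grid $s^{-C_1}\mathbb Z^d$ containing $\xi$, and let $Q'$ be the concentric cube of side $s^{-C_1/2}$. The residuals are quadratic, so the Jacobian varies by at most $s^{O(1)-C_1/2}$ on $Q'$. On $Q$ we have $|f_b|\le s^{O(1)-C_1}$ for $b\in B$. Apply the inverse function theorem. For each $u$ in a neighborhood of the range of this coordinate on $Q$, there is a unique point $\xi(u)\in Q'$ with that coordinate and with $f_b=0$ for all $b\in B$. It depends analytically on $u$.

\paragraph{The edges to be settled.}
The edges of $S^+$ at the points of $H$ form a large set, because $P_H\subseteq P^+$. Consider these edges on a line $\ell$. Let $(p,\ell)$ have the smallest absolute residual. Let $(p',\ell)$ have the smallest among those with $|x_{p'}-x_p|\ge t'$, for a small constant $t'$. Put into $U$ the edges of $\ell$ whose absolute residual is at least that of $(p',\ell)$. Every omitted edge has abscissa within $t'$ of $x_p$. So by Lemma~\ref{lem:split}, $U$ is large if $t'$ is small. Define
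\[
\tau_\ell=\max\big\{|f(p,\ell)|,\ |f(p',\ell)|,\ \max_{b\in B}|f_b|\big\}.
\]
By the choice of $\tau$, every $e\in U$ on $\ell$ has $|f_e|\ge\tau_\ell/2$ for our input.

For $e=(q,\ell)\in U$, let $\alpha=(x_{p'}-x_q)/(x_{p'}-x_p)$. Linear interpolation along $\ell$ gives
\[
f_e=\alpha f(p,\ell)+(1-\alpha)f(p',\ell)+g_e,\qquad g_e=y_q-\alpha y_p-(1-\alpha)y_{p'} .
\]
Here $\alpha$ and $g_e$ are rational functions of $\xi$ with bounded first and second derivatives on $Q'$. Put $F_e(u)=g_e(\xi(u))$. Apply the mean value theorem to $g_e$ and the $f_b$ on the segment from $\xi(u)$ to $\xi$. For \emph{every} input with $\xi\in Q$, it gives
\begin{equation}\label{eq:lin}
|f_e-F_e(u)-R_e|\le s^{O(1)-C_1/2}\,\tau_\ell .
\end{equation}
Here $R_e$ is a fixed linear combination of $f(p,\ell)$, $f(p',\ell)$ and the $f_b$. The absolute values of its coefficients sum to at most $\Lambda=s^{C_2}$, for an absolute integer $C_2\ge1$ independent of $C_1$. Put $\rho=\Lambda^{-3}$. Choose $C_1$ so that the error in~\eqref{eq:lin} is at most $\rho\tau_\ell$, and then choose $C_0$ large enough for all expressions and equations used in the proof.

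\paragraph{The remaining parameter.}
Let $e,e'\in U$ and $r\in\rho\mathbb Z\cap[-2,2]$. Unless $F_e-rF_{e'}$ vanishes identically, each of its zeros comes from an isolated real solution of the system $f_b=0$ $(b\in B)$, $g_e=rg_{e'}$. So these zeros belong to $\Theta$. Two queries with thresholds from $T$ confine $u$ to an interval containing at most one member of $\Theta$. Let $I$ be its intersection with the range of $u$ on $Q$. Let $u_0$ be the member of $\Theta$ in $I$, or any point of $I$ if there is none.

Split $U$ into two classes by the parity of the order of vanishing of $F_e$ at $u_0$, placing identically zero functions in either class. Sort each class by decreasing order of vanishing, and then by increasing absolute value of the leading Taylor coefficient. If $e$ precedes $e'$ in a class, then on $I$
\begin{equation}\label{eq:ratio}
F_e=r(u)F_{e'},\quad\text{where }|r|\le2,\ \ r\text{ varies by at most }2\rho,\ \ \text{and }r\text{ does not change sign.}
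\end{equation}
This is trivial if $F_e\equiv0$. Otherwise $r=F_e/F_{e'}$ is analytic on $I$, has $|r(u_0)|\le1$, and has even order at $u_0$. Unless it is constant, it takes no value in $\rho\mathbb Z\cap[-2,2]$ away from $u_0$. This proves~\eqref{eq:ratio}.

\paragraph{The queries.}
We record the following facts about our input, using $O(s)$ queries in all.
\begin{enumerate}
\item The signs of the factors by which the coordinate changes multiplied the residuals, and the facts $\xi\in Q$ and $u\in I$.
\item Which $b\in B$ maximizes $|f_b|$, and every $f_b$ to within $\rho$ times this maximum.
\item For each line, which of the three terms attains $\tau_\ell$, whether $\tau_\ell=0$, and each of the three residuals in these terms to within $\rho\tau_\ell$.
\item For each line $\ell$ and each class, let $e_1$ be the first edge of $\ell$ in the class with $|F_{e_1}(u)|>20\Lambda\tau_\ell$. Let $e_0$ be the preceding edge of $\ell$ in the class, or the last one if $e_1$ does not exist. Record the sign of $f_{e_1}$, the inequality $|f_{e_1}|>18\Lambda\tau_\ell$, and $f_{e_0}$ to within $\rho\tau_\ell$. Omit the queries for an edge that does not exist.
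\end{enumerate}

Consider any input giving the same answers, and a line with $\tau_\ell>0$. By~\eqref{eq:lin} and items 2 and 3, $(f_e-F_e(u))/\tau_\ell$ lies in a fixed interval of length $O(\Lambda\rho)$ inside $[-2\Lambda,2\Lambda]$. Hence $|F_{e_1}(u)|>16\Lambda\tau_\ell$, and its sign is that of $f_{e_1}$. By~\eqref{eq:ratio}, for $e_1$ and every later edge $e$ of $\ell$ in the class, $F_e(u)$ has a fixed sign and absolute value above $8\Lambda\tau_\ell$. This fixes the sign of $f_e$.

Likewise, $F_{e_0}(u)/\tau_\ell$ is $O(\Lambda)$ and is known to within $O(\Lambda\rho)$. By~\eqref{eq:ratio}, for $e_0$ and every earlier edge $e$ of $\ell$ in the class, $f_e/\tau_\ell$ is known to within $O(\Lambda\rho)=o(1)$. On our input it has absolute value at least $1/2$, so its sign is fixed as well.

If $\tau_\ell=0$, then $f_e=F_e(u)$ exactly. The argument for $e_1$ is unchanged, and $f_{e_0}=0$ forces all earlier residuals to vanish.

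Thus $\cost(U)=O(s)$, while $|U|=s^{4/3-o(1)}$. This contradicts~\eqref{eq:irr} and proves Lemma~\ref{lem:main}.

\subsection{Putting things together}

With Lemma~\ref{lem:main} proved, bound~\eqref{eq:depth} gives our main result.

\begin{theorem}\label{thm:tree}
For an absolute constant $\eps>0$, the closest points for $n$ segments among $n$ points in the plane can be found by a bounded-degree algebraic decision tree of depth $O(n^{4/3-\eps})$. Each test involves $O(1)$ input objects.
\end{theorem}

As in~\cite{CZ,Wang}, a tree for small instances gives a uniform algorithm.

\begin{theorem}\label{thm:ram}
For an absolute constant $\eps>0$, the segment-closest-point problem can be solved deterministically in $O(n^{4/3}/\log^\eps n)$ time on the real RAM.
\end{theorem}

\begin{proof}
The tree of Section~\ref{sec:alg} for size $b$ can be built in $2^{b^{O(1)}}$ time. Indeed, its possible tests number $2^{b^{O(1)}}$ and have coefficients of $2^{b^{O(1)}}$ bits, so their sign patterns can be listed within this time~\cite{BPR}. Given this list, we find smallest certificates by exhaustive search and majorities by counting. The tree has $2^{O(b^{4/3})}$ nodes.

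Take $b=\lceil\log^cn\rceil$, with the constant $c>0$ so small that the construction takes $O(n)$ time. Store the coefficients in real registers, so that each test takes $O(1)$ time. Apply~\eqref{eq:rec} once to reach size $\log^9n$, in $O(n^{4/3}/\log n)$ time. Apply it again to reach size $b$, in $O(n^{4/3}b^{-1/3}(\log\log n)^2)$ time. This leaves $O((n/b)^{4/3})$ subproblems. The tree solves each in $O(b^{4/3-\eps_2})$ time.
\end{proof}

\section{Hopcroft's problem and the line case}\label{sec:hop}

Now let the input be $n$ points and $n$ lines. Vertical lines are handled by sorting, so assume there are none.

\begin{theorem}
For an absolute constant $\eps>0$, a bounded-degree algebraic decision tree of depth $O(n^{4/3-\eps})$ determines the signs of all $n^2$ point--line pairs. In deterministic $O(n^{4/3}/\log^\eps n)$ time on the real RAM, we can count the points above, on, and below each line, and hence solve Hopcroft's problem. Both bounds also hold for finding the closest point to each line.
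\end{theorem}

\begin{proof}
A primal and a dual cutting give recurrence~\eqref{eq:rec} for the counting problem~\cite{Mat,CZ}. The reduction determines the sign of every pair that is not passed to a subproblem. The exploration learns the answers to all queries of a subproblem, and its certificate is the set given by Corollary~\ref{cor:cert}. The rest of Section~\ref{sec:alg} and the proof of Theorem~\ref{thm:ram} apply unchanged, with the counts stored at the leaves of the tree. For closest points, use Lemma~\ref{lem:explore} with no endpoints and with the whole plane as the slab.
\end{proof}

\end{document}
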